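\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\itm}[1]{${\sf (#1)}\;$}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\setlength{\parindent}{6mm}
\setlength{\parskip}{3pt plus 5pt minus 0pt}

\centerline{\Large\textbf{On $m$-quasiinvariants of a hyperplane arrangement}}
\vskip 4mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\footnotesize
Let $\Sigma$ be an arrangement of hyperplanes with multiplicities in a Euclidean space, and $Q$ its algebra of quasiinvariants. Etingof and Ginzburg \cite{EG} proved that $Q$ is Cohen-Macaulay and Gorenstein for Coxeter arrangements, and asked what happens for other arrangements. We show that a finitely generated $Q$ is Gorenstein exactly when $\Sigma$ admits a Chalykh-Veselov Baker-Akhiezer function. For real arrangements this is equivalent to being a locus configuration, and we classify the irreducible ones of rank at least three: they are the Coxeter arrangements and the two deformed root systems of Chalykh, Feigin and Veselov.
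\end{abstract}

\section{Definitions and main results}

Let $V$ be an $n$-dimensional complex vector space with a nondegenerate symmetric form. An {\it arrangement} $\Sigma$ is a finite set of hyperplanes $\Pi_\alpha=\{(\alpha,x)=0\}$, $(\alpha,\alpha)=1$, with positive integer multiplicities $m_\alpha$. We write $\alpha$ also for the hyperplane and for the function $(\alpha,x)$, and $s_\alpha$ for the reflection. Put
$$\delta=\prod_{\alpha\in\Sigma}\alpha^{m_\alpha},\qquad M=\sum_{\alpha\in\Sigma}m_\alpha .$$
We call $\Sigma$ {\it nondegenerate} if the form is nondegenerate on every intersection of its hyperplanes. This is automatic if $\Sigma$ is {\it real}, i.e. comes from a real Euclidean space.

Let $\OO_\alpha$ be the ring of rational functions with no pole along $\Pi_\alpha$, and let $Q_\alpha$ be the subring of those $f$ for which $f-s_\alpha f\in\alpha^{2m_\alpha+1}\OO_\alpha$. Put $U_\alpha=\alpha^{-m_\alpha}Q_\alpha$. The algebra of {\it quasiinvariants} $Q$ and the $Q$-module $U$ are
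$$Q=\C[V]\cap\bigcap_\alpha Q_\alpha,\qquad U=\C[V][\delta^{-1}]\cap\bigcap_\alpha U_\alpha .$$
We consider two conditions on $\Sigma$, each imposed for all $\alpha\in\Sigma$, $x\in\Pi_\alpha$ and $1\le j\le m_\alpha$:
\begin{align*}
\sum_{\beta\ne\alpha}\frac{m_\beta(\alpha,\beta)^{2j-1}}{(\beta,x)^{2j-1}}&=0,\tag{B}\\
\sum_{\beta\ne\alpha}\frac{m_\beta(m_\beta+1)(\alpha,\beta)^{2j-1}}{(\beta,x)^{2j+1}}&=0.\tag{L}
\end{align*}
An arrangement satisfying (L) is called a {\it locus configuration} \cite{CFV}. The Baker-Akhiezer function of \cite{CV} exists if and only if both conditions hold; see \cite{CFV}, \cite{FJ}.

Below, $f_1,\dots,f_n$ is any homogeneous system of parameters in $Q$, and $d_i=\deg f_i$.

\begin{theorem}\label{free}
\itm{i} The algebra $Q$ is finitely generated if and only if $\Sigma$ is nondegenerate.

\itm{ii} For a nondegenerate locus configuration, $U$ is a free module of rank $d_1\cdots d_n$ over $\C[f_1,\dots,f_n]$.
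\end{theorem}

\begin{theorem}\label{gor}
Let $\Sigma$ be nondegenerate.

\itm{i} The algebra $Q$ is Gorenstein if and only if {\rm (B)} holds.

\itm{ii} In that case {\rm (L)} holds, $Q$ is free of rank $d_1\cdots d_n$ over $\C[f_1,\dots,f_n]$, and $Q/(f_1,\dots,f_n)$ satisfies Poincar\'e duality with top degree $2M+\sum(d_i-1)$.
\end{theorem}

To state the classification we recall two families from \cite{CFV}. Let $\kappa$ be a positive integer, and let $e_1,\dots,e_r,y$ be orthogonal vectors with $(e_i,e_i)=1$, $(y,y)=\kappa$. We list normal vectors, without normalizing them, and their multiplicities:
$$\begin{array}{ll}
A_r(\kappa):& e_i-e_j\ (\kappa),\quad e_i-y\ (1);\\[2pt]
C_{r+1}(a,b):& e_i\pm e_j\ (\kappa),\quad e_i\pm y\ (1),\quad e_i\ (a),\quad y\ (b).
\end{array}$$
In the second family $a\ge1$ and $b\ge 0$ are integers with $2a+1=\kappa(2b+1)$, and $y$ is omitted if $b=0$. For $C_2(a,b)$, $\kappa$ need not be an integer. By a {\it Coxeter arrangement} we mean the reflection hyperplanes of a finite Coxeter group, with invariant multiplicities. An arrangement is {\it irreducible} if its normals do not split into two nonempty orthogonal subsets.

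\begin{theorem}\label{real}
For a real arrangement $\Sigma$ the following are equivalent.

\itm{i} The algebra $Q$ is Gorenstein.

\itm{ii} $\Sigma$ is a locus configuration.

\itm{iii} Every irreducible component of $\Sigma$ is a Coxeter arrangement, $A_r(\kappa)$, $C_{r+1}(a,b)$, or a locus configuration of rank two.
\end{theorem}

{\bf Remarks.} \itm{i} A Coxeter arrangement satisfies (B) by symmetry. Taking the basic invariants for $f_i$, we recover from Theorem \ref{gor} the two main theorems of \cite{EG}. For two lines, (B) says that they are perpendicular. This is the example that led Etingof and Ginzburg to ask about general arrangements.

\itm{ii} Feigin and Veselov \cite{FV} proved freeness for $A_r(\kappa)$ and $C_{r+1}(a,b)$. They proved the Gorenstein property in rank two and expected it in all ranks. Feigin and Johnston \cite{FJ} showed that the Gorenstein property is equivalent to the existence of the Baker-Akhiezer function for planar arrangements with at most one multiplicity above $1$. Burban and Zheglov \cite{BZ} showed that in the plane $Q$ is always Cohen-Macaulay, and found its canonical module when the lines are those of a dihedral group.

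\itm{iii} Theorem \ref{real} solves the classification problem for locus configurations (see \cite{CFV}, \cite{BC}) in the real case of rank at least three. It also shows that every real locus configuration has a Baker-Akhiezer function in the sense of \cite{CV}, which answers a question in \cite[Section 8]{FJ}. In rank two the locus configurations are given by Wronskians (Theorem \ref{BL}). We do not obtain a more explicit list of the real ones; see the remark at the end of the paper.

\section{The Calogero-Moser operator}

In coordinates consisting of $t=\alpha$ and coordinates on $\Pi_\alpha$, the ring $Q_\alpha$ consists of the functions in $\OO_\alpha$ whose Taylor series in $t$ omits $t,t^3,\dots,t^{2m_\alpha-1}$. A unit of $\OO_\alpha$ lies in $Q_\alpha$ if and only if the series of its logarithm omits these powers. Put
$$L=\Delta-u,\qquad u=\sum_\alpha m_\alpha(m_\alpha+1)\alpha^{-2}.$$
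Then (L) says that $u-m_\alpha(m_\alpha+1)\alpha^{-2}\in Q_\alpha$ for all $\alpha$. Condition (B) says that $\delta\alpha^{-m_\alpha}$, or equivalently any nonzero power of it, lies in $Q_\alpha$ for all $\alpha$.

A {\it subsystem} of $\Sigma$ consists of all hyperplanes whose normals lie in a given subspace. Grouping the terms of (B) and (L) by their poles on $\Pi_\alpha$, we see that each condition holds for $\Sigma$ if and only if it holds for all subsystems of rank two. In particular, both conditions pass to subsystems.

\begin{lemma}\label{basic}
\itm{i} {\rm \cite{CFV}} Condition {\rm (L)} implies $LU\subset U$.

\itm{ii} Condition {\rm (B)} implies {\rm (L)}, $U=\delta^{-1}Q$, and
$$\Delta\delta^{\pm1}=\delta^{\pm1}\sum_\alpha m_\alpha(m_\alpha\mp1)\alpha^{-2}.$$
\end{lemma}

\begin{proof}
Fix $\alpha$ and put $m=m_\alpha$. The powers of $t$ allowed in $U_\alpha$ are $-m,-m+2,\dots,m$ and all powers above $m$. The operator $\partial_t^2-m(m+1)t^{-2}$ sends $t^j$ to $(j+m)(j-m-1)t^{j-2}$. Hence $L_\alpha=\Delta-m(m+1)t^{-2}$ preserves $U_\alpha$, and (i) follows.

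Assume (B). The function $\sum_{\alpha\ne\beta}m_\alpha m_\beta(\alpha,\beta)\alpha^{-1}\beta^{-1}$ has no poles, by the case $j=1$. Having degree $-2$, it vanishes. This gives the formula for $\Delta\delta^{\pm1}$. Also $U_\alpha=\delta^{-1}Q_\alpha$, so $U=\delta^{-1}Q$. Finally, $(u-m(m+1)t^{-2})\delta^{-1}=L_\alpha\delta^{-1}\in\delta^{-1}Q_\alpha$, which is (L).
\end{proof}

\section{An ideal of the Weyl algebra}

Let $D$ be the algebra of differential operators on $V$ with polynomial coefficients. It is a Noetherian domain of finite global dimension, and it contains every operator with rational coefficients that preserves $\C[V]$. Put
$$\MM=\{P\in D[\delta^{-1}]:\ P(\C[V])\subset U\}.$$
This is a right $D$-module with $\delta D\subset\MM\subset\delta^{-1}D$, so it is finitely generated. For Coxeter arrangements it is projective \cite{BEG}. Berest and Chalykh \cite{BC} proved reflexivity for a class of configurations containing all locus configurations, and asked about projectivity. The next theorem answers this for locus configurations. The use of two localizations, in $x$ and in $\partial$, comes from \cite{BC}, and the formula for the operator $S$ goes back to Berest \cite{B1}.

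\begin{theorem}\label{proj}
For every locus configuration, $\MM$ is a projective $D$-module.
\end{theorem}

\begin{proof}
We use induction on the number of hyperplanes; if there are none, $\MM=D$. It suffices to show that the left $D$-module $N=\Ext^i_D(\MM,D)$ vanishes for each $i>0$.

Let $x\notin\bigcap\Pi_\alpha$. Let $\MM_x$ be the module attached to the hyperplanes through $x$, and let $f$ be the product of the remaining $\alpha$. If $P$ lies in one of $\MM,\MM_x$, then $Pf^k$ lies in the other for large $k$. So the two modules have the same localization at $f$, and $N[f^{-1}]=0$ by induction. Thus $N$ is supported on $\bigcap\Pi_\alpha$, and every $\alpha$ acts on $N$ locally nilpotently. If $\partial_\alpha v=0$ and $\alpha^kv=0$ with $k\geq 1$, then $k\alpha^{k-1}v=\partial_\alpha\alpha^kv=0$. It follows that each $\partial_\alpha$ is injective on $N$, and hence so is $\delta(\partial)=\prod\partial_\alpha^{m_\alpha}$.

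Now apply the map $P\mapsto LP-P\Delta$ to $\delta$ exactly $M$ times, and call the result $S$. Define $S^\vee$ in the same way from $P\mapsto\Delta P-PL$. By Lemma \ref{basic}(i), $S(\C[V])\subset U$ and $S^\vee(U)\subset\C[V]$. Both maps act on principal symbols as $2(\xi,\partial_x)$. So $S$ and $S^\vee$ have order $M$ and symbol $2^MM!\,\delta(\xi)$, and both are homogeneous of degree $-M$. Thus $S^\vee S\in D$ has order $2M$ and degree $-2M$. Such an operator has constant coefficients, so $S^\vee S$ is a nonzero multiple of $\delta(\partial)^2$.

Therefore $\MM$ is isomorphic to a right ideal $S^\vee\MM\subset D$ containing $\delta(\partial)^2$. It becomes free after localization at $\delta(\partial)$, so $\delta(\partial)$ acts on $N$ locally nilpotently. Since it also acts injectively, $N=0$.
\end{proof}

\begin{proposition}\label{retract}
For a locus configuration there are $P_i,T_i\in D[\delta^{-1}]$, $1\le i\le r$, with $P_i(\C[V])\subset U$, $T_i(U)\subset\C[V]$ and $\sum P_iT_i=1$.
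\end{proposition}

\begin{proof}
The localization of $\MM$ at $\delta$ is $D[\delta^{-1}]$, so any homomorphism $\MM\to D$ is left multiplication by an element of $D[\delta^{-1}]$. The dual basis lemma gives $P_i\in\MM$ and $T_i$ with $T_i\MM\subset D$ and $\sum P_iT_i=1$.

Let $h\in U$ and $\alpha\in\Sigma$. The operator $E=\prod_{j=1}^{m_\alpha}\bigl(1-\frac{\alpha\partial_\alpha}{2j-1}\bigr)$ maps $\OO_\alpha$ to $Q_\alpha$ and fixes $1$. Put $f=\prod_{\beta\ne\alpha}\beta$. For large $k$ the operator $P=hEf^k$ lies in $\MM$, so $T_i(h)=(T_iP)(f^{-k})\in\OO_\alpha$. As $\alpha$ is arbitrary, $T_i(h)$ is a polynomial.
\end{proof}

\section{Proof of Theorems \ref{free} and \ref{gor}}

{\bf Proof of Theorem \ref{free}.} (i) Suppose that $X$ is an intersection of hyperplanes and $0\ne v\in X\cap X^\perp$. Then $v$ is a combination of normals of hyperplanes containing $X$. So $\partial_vq=0$ on $X$ for all $q\in Q$, and every $q$ is constant on $\C v$. Hence $\C[V]$ is not finite over $Q$. Since $\delta^2\C[V]$ is an ideal of $Q$, the ring $Q$ is not Noetherian.

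Let $\Sigma$ be nondegenerate. We show by induction on $n$ that for each $x\ne0$ there is a homogeneous $q\in Q$ of positive degree with $q(x)\ne0$. This implies that $\C[V]$ is finite over $Q$ and that $Q$ is finitely generated.

Let $X$ be the intersection of the hyperplanes through $x$. They form a nondegenerate arrangement in $X^\perp$. By induction its quasiinvariants contain a homogeneous system of parameters $f'$ for $\C[X^\perp]$, and $\C[V]$ is free of finite rank over $A=\C[X][f']$. Put $g=\lambda\prod_{\beta(x)\ne0}\beta^{2m_\beta}$, where $\lambda$ is linear and $\lambda(x)\ne0$. Let $q\in A$ be the norm of $g$. It lies in $A$ and is divisible by $g$, so $q\in Q$. Also $q(x)\ne0$, since $x$ is the only point in its fiber over $\operatorname{Spec}A$.

(ii) Here we follow the idea, used in \cite{BEG} by way of \cite{VdB}, that differential operators control local cohomology. Let $f\in Q$. The commutator with $f$ preserves the class of operators mapping $U$ to $\C[V]$, and for such an operator $T$,
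$$Tf^{-1}=\sum_{j\ge0}f^{-j-1}(\operatorname{ad}f)^j(T).$$
So $T$ maps $U[f^{-1}]$ to $\C[V][f^{-1}]$. The same applies to operators in the opposite direction. By Proposition \ref{retract}, the \v Cech complex of $U$ with respect to $f_1,\dots,f_n$ is a retract, as a complex of vector spaces, of that of $\C[V]^r$. The latter has cohomology only in degree $n$. Thus the finite graded $\C[f_1,\dots,f_n]$-module $U$ has depth $n$, and it is free. Its rank is $[\C(V):\C(f_1,\dots,f_n)]=d_1\cdots d_n$. \qed

\medskip
We will use the following standard facts \cite{KW}. The canonical module of an irreducible affine variety of dimension $n$ is naturally a module of rational $n$-forms, compatibly with restriction to open sets. Membership in it can be tested outside any subset of codimension two. For a smooth variety it consists of the regular forms, and for a hypersurface it is generated by the Poincar\'e residue.

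\medskip
{\bf Proof of Theorem \ref{gor}.} We first show that the canonical module of $Q$ is $\Omega\,dx$, where $dx$ is a constant volume form and
$$\Omega=\C[V][\delta^{-1}]\cap\bigcap_\alpha\alpha^{-2m_\alpha}Q_\alpha .$$
For the single hyperplane $t=0$ of multiplicity $m$, the algebra of quasiinvariants is $B_\alpha=\C[\Pi_\alpha][t^2,t^{2m+1}]$. This is a hypersurface, and its Poincar\'e residue is a multiple of $t^{-2m}dx$. In general put $g=\prod_{\beta\ne\alpha}\beta^{2m_\beta}$ and $h_\alpha=g\cdot s_\alpha g$. Then $h_\alpha B_\alpha\subset Q$, so $Q[h_\alpha^{-1}]=B_\alpha[h_\alpha^{-1}]$. Also $Q[\delta^{-2}]=\C[V][\delta^{-1}]$. These open sets cover $\operatorname{Spec}Q$ outside codimension two, which proves the formula.

Suppose that $Q$ is Gorenstein. Then $\Omega=gQ$ for a homogeneous $g$. Localizing to the same open sets, we see that $g$ is a unit in $\C[V][\delta^{-1}]$ with a pole of order $2m_\alpha$ along each $\Pi_\alpha$. So $g$ is a constant multiple of $\delta^{-2}$. Hence $\delta^{-2}\alpha^{2m_\alpha}\in Q_\alpha$ for all $\alpha$, which is (B).

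Conversely, assume (B). By Lemma \ref{basic}, (L) holds and $Q\cong U$. So $Q$ is free of the stated rank by Theorem \ref{free}, hence Cohen-Macaulay. Moreover $\Omega=\delta^{-2}Q$, so $Q$ is Gorenstein. The generator $\delta^{-2}dx$ has degree $n-2M$. Therefore the Gorenstein algebra $Q/(f_1,\dots,f_n)$ has its socle in degree $2M-n+\sum d_i$. \qed

\section{Real arrangements in the plane}

From now on $\Sigma$ is real. Call a hyperplane {\it light} if its multiplicity is $1$ and {\it heavy} otherwise. Call it a {\it mirror} if its reflection preserves $\Sigma$ with multiplicities; this can be checked in the subsystems of rank two containing it. Let $\Sigma^-$ be the arrangement obtained by lowering all multiplicities by $1$, so that the light hyperplanes disappear.

In the plane, let $\theta_\alpha$ be the polar angles of the lines, and put
$$\delta(\theta)=\prod_\alpha\sin^{m_\alpha}(\theta-\theta_\alpha),\qquad v_\Sigma=\sum_\alpha\frac{m_\alpha(m_\alpha+1)}{\sin^2(\theta-\theta_\alpha)}.$$
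We need the following known description.

\begin{theorem}\label{BL}
{\rm (\cite{BL}, \cite{B2}, \cite[Section 4]{CFV})} A planar arrangement is a locus configuration if and only if $v_\Sigma=-2(\log W)''$, where $W$ is the Wronskian of functions $\cos(k_j\theta+c_j)$, $1\le j\le r$, with integers $0<k_1<\dots<k_r$ and $c_j\in\C$. \qed
\end{theorem}

\begin{proposition}\label{lower}
Let $\Sigma$ be a real locus configuration of any rank. Then {\rm (B)} holds, and $\Sigma^-$ is a locus configuration. In the plane,
\begin{equation}\label{ode}
-\delta''+v_{\Sigma^-}\delta=M^2\delta .
\end{equation}
\end{proposition}

\begin{proof}
It suffices to treat the plane. Let $W_j$ be the Wronskian of the first $j$ functions, with $W_0=1$. Put
$$v_j=-2(\log W_j)'',\quad \ell_j=-\partial_\theta^2+v_j,\quad \chi_j=W_j/W_{j-1},\quad w_j=\chi_j'/\chi_j .$$
These are related by the Darboux-Crum formulas
$$\ell_{j-1}-k_j^2=-(\partial+w_j)(\partial-w_j),\qquad \ell_j-k_j^2=-(\partial-w_j)(\partial+w_j).$$
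As $|\im\theta|\to\infty$, the function $\chi_j^{-1}$ decays like $e^{-k_j|\im\theta|}$. Up to scaling it is the only decaying solution of $\ell_jf=k_j^2f$. So if $v_j$ is real on the real axis, then so are $w_j$ and $v_{j-1}=v_j+2w_j'$. Thus all $v_j$ and $w_j$ are real.

Near any point, with local coordinate $t$, the coefficient of $t^{-2}$ in $v_j$ is $\mu_j(\mu_j+1)$ for an integer $\mu_j\ge0$. Meromorphic eigenfunctions of $\ell_j$ have order $\mu_j+1$ or $-\mu_j$ there. By induction on $j$ there are three possibilities: $\mu_j=\mu_{j-1}=0$ and $\chi_j$ has order $0$; or $\mu_j=\mu_{j-1}+1$ and $\chi_j$ has order $\mu_j$; or $\mu_j=\mu_{j-1}-1$ and $\chi_j$ has order $-\mu_{j-1}$.

Fix a real $k>k_r$, and put $\psi_0=e^{ik\theta}$, $\psi_j=(\partial-w_j)\psi_{j-1}$. Then $\ell_j\psi_j=k^2\psi_j$ and $(\partial+w_j)\psi_j=-(k^2-k_j^2)\psi_{j-1}$. Hence on the real axis
$$\im(\overline{\psi_j}\psi_j')=k\prod_{i\le j}(k^2-k_i^2)>0 .$$
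So $\psi_j$ has order exactly $-\mu_j$ at every real point, and the number $\Phi_j=\int_0^\pi\im(\psi_j'/\psi_j)\,d\theta$ is positive.

The $\pi$-periodic function $g=\psi_j/\psi_{j-1}$ satisfies
$$g=\frac{\psi_{j-1}'}{\psi_{j-1}}-w_j,\qquad \frac{k^2-k_j^2}{g}=-\frac{\psi_j'}{\psi_j}-w_j .$$
So $\arg g\in(0,\pi)$ at the real points of the first kind. At a real point of the second kind $g\sim-c/t$, and at one of the third kind $g\sim ct$, with $c>0$ in both cases. Thus $\arg g$ jumps by $\pi(\mu_j-\mu_{j-1})$ at each point, and $\Phi_j-\Phi_{j-1}$ is minus the sum of these jumps over a period. All poles of $v_r$ are real, so $\Phi_r=\pi(k-M)$. Therefore $k>M$ for every $k>k_r$, that is, $k_r\ge M$.

The function $\delta/\chi_r$ is then entire and bounded, hence constant. So $k_r=M$ and $v_{r-1}=v_\Sigma+2(\log\delta)''=v_{\Sigma^-}$. This proves (\ref{ode}), and $\Sigma^-$ is a locus configuration by Theorem \ref{BL}. Finally, put $t=\theta-\theta_\alpha$ and $m=m_\alpha$. By (L), the series $v_\Sigma-m(m+1)t^{-2}$ has no odd terms of degree below $2m$. The recursion for the coefficients in $\ell_r\delta^{-1}=M^2\delta^{-1}$ shows that the same is true of $t^m\delta^{-1}$. This is (B).
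\end{proof}

In particular, at each line $\beta$ of a real planar locus configuration we have the equilibrium equation
\begin{equation}\label{eq}
\sum_{\gamma\ne\beta}m_\gamma\cot(\theta_\beta-\theta_\gamma)=0 .
\end{equation}
A {\it gap} is the angle between two consecutive lines. We say that $\Sigma$ has {\it type} $(a,1^r)$ if it consists of a line of multiplicity $a\ge1$ and $r$ light lines. The gaps of $A_2(a)$ are $\phi_a,\ \pi-2\phi_a,\ \phi_a$, where
\begin{equation}\label{triple}
\tan^2\phi_a=2a+1,\qquad \cos^2\phi_a=\frac1{2a+2},\qquad \cot(\pi-2\phi_a)=a\cot\phi_a .
\end{equation}
Note that $\phi_a\ge\pi/3$.

\begin{lemma}\label{plane}
Let $\Sigma$ be a real planar locus configuration with $N\ge2$ lines.

\itm{i} Suppose a reflection preserves $\Sigma^-$ and maps some line of $\Sigma$ to a line of $\Sigma$ of the same multiplicity. Then it preserves $\Sigma$. In particular, lines of maximal multiplicity are mirrors.

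\itm{ii} If $N=2$, the lines are perpendicular. If $N\ge3$, all gaps are acute.

\itm{iii} If $N=3$ and there is a light line, then $\Sigma=A_2(a)$. If a mirror of multiplicity $a$ is followed by a light line at angle $\phi$, and then by a line of multiplicity $b$ perpendicular to the mirror, then $\Sigma=C_2(a,b)$ and $\tan^2\phi=\frac{2a+1}{2b+1}$.

\itm{iv} If $N\ge4$, the two gaps adjacent to a light line add up to at most $\pi/2$.

\itm{v} In type $(a,1^r)$, the gaps $g_1,\dots,g_{r+1}$, counted from the first line, satisfy $g_j=g_{r+2-j}$. They are equal if $a=1$. If $a>1$, then $g_j>g_{j+1}$ for $j\le r/2$.

\itm{vi} If $N\ge3$, a gap between two light lines is at most $\pi/3$.
\end{lemma}

\begin{proof}
(i) The function $\delta$ and its reflection both solve (\ref{ode}), and both vanish to order $m_\beta$ at some $\theta_\beta$. The exponents there are $m_\beta$ and $1-m_\beta$, so the two solutions are proportional. The last claim follows by induction on the maximal multiplicity.

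(ii) If a gap adjacent to $\beta$ is at least $\pi/2$, no two terms of (\ref{eq}) have opposite signs. So they all vanish.

(iii) By symmetry the lines are at angles $0,\pm\phi$, and $\pi/2$ in the second case. Equation (\ref{eq}) reads $a\cot\phi+\cot2\phi=b\tan\phi$, with $b=0$ in the first case.

(iv) Suppose this fails for a light line $\beta$. Then all other lines lie in an arc $J$ of length less than $\pi/2$ which avoids $\beta$. Choose a mirror $\alpha\ne\beta$ by (i). Place it at angle $0$, and $\beta$ at $\theta\in(0,\pi/2]$. The lines other than $\beta$ and $s_\alpha\beta$ form a symmetric set, with extreme members $\pm\xi\in J$. Here $0<\xi<\min(\theta,\pi/4)$, because $N\ge4$.

If $\theta=\pi/2$, the only negative term of (\ref{eq}) at $\xi$ is $-\tan\xi$, and it is outweighed by $m_\alpha\cot\xi$. If $\theta<\pi/2$, then $-\theta\in J$, so $\theta+\xi<\pi/2$. Equation (\ref{eq}) at $\theta$ gives $\cot\theta+\cot2\theta<0$. So $\theta>\pi/3$ and $\xi<\pi/6<\theta-\xi$. Now the only negative term at $\xi$ is $-\cot(\theta-\xi)$, which is again outweighed by $m_\alpha\cot\xi$. Both cases are impossible.

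(v), (vi) We use Sturm comparison. Let a light line at $\theta$ have gaps $g_-,g_+$ on its two sides, and put $v=v_{\Sigma^-}$. Suppose $v(\theta-s)\ge v(\theta+s)$ for $0<s<\min(g_-,g_+)$. By (\ref{ode}), the Wronskian $f_-'f_+-f_-f_+'$ of the functions $f_\pm(s)=|\delta(\theta\pm s)|$ is nondecreasing from $0$. Hence $g_-\ge g_+$, and strictly so if the inequality for $v$ is strict. Together with (i), this gives (v).

The function $v$ is convex between consecutive heavy lines. So for a gap between two light lines, the comparison applies at the end where $v$ is larger. It shows that this gap is at most one of its neighbors. Now (vi) follows from (iv) if $N\ge4$, and from (iii) if $N=3$.
\end{proof}

\section{An arithmetic lemma}

\begin{lemma}\label{arith}
There is no real planar locus configuration with $\Sigma^-=A_2(a)$, $a\ge2$.
\end{lemma}

\begin{proof}
Suppose $\Sigma$ is one. Let $\chi=\sin^a\theta\,(\sin^2\theta-\sin^2\phi_a)$, which is the function $\delta$ of $\Sigma^-$. It is an eigenfunction of $\ell=-\partial^2+a(a-1)/\sin^2\theta$, and the corresponding Darboux transform of $\ell$ has potential $v_{\Sigma^-}$. By (\ref{ode}), $f=\delta'+\delta\chi'/\chi$ satisfies $\ell f=M^2f$. This function has order exactly $a$ at $0$ and vanishes at $\phi_a$. Hence, for $0<\theta<\pi/2$, it is a nonzero multiple of $\sin^a\theta\,F(\sin^2\theta)$, where
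$$F(t)=\sum_{j\ge0}\frac{(-\nu)_j(\nu+a)_j}{j!\,(A)_j}\,t^j,\qquad A=a+\tfrac12,\quad \nu=\tfrac{M-a}2>1 .$$
So $F$ vanishes at $t_0=\sin^2\phi_a=A/(a+1)$.

Let $q=p^e$ be the largest prime power dividing $2a+1$. Then $q\ge5$ and $2a+1\le q^{(q-1)/2}$. If $\nu\in\Z$, then $F$ is a polynomial with rational coefficients. Otherwise, by Euler's transformation, it is such a polynomial times $(1-t)^{1/2}$. In both cases the series $F(t_0)=\sum T_j$ converges to $0$ also in $\mathbb Q_p$.

We have $T_0+T_1=-(\nu-1)(\nu+a+1)/(a+1)\ne0$, and for $j\ge2$
$$\frac{T_j}{T_0+T_1}=-\frac{\nu(\nu+a)\,(2-\nu)_{j-2}\,(\nu+a+2)_{j-2}}{j!\,(A+1)_{j-1}}\;t_0^{j-1}.$$
Let $\operatorname{ord}$ be the $p$-adic valuation. Since $\nu,A\in\Z_p$, each Pochhammer symbol in the numerator is divisible by $(j-2)!$. Also
$$\operatorname{ord}(A+1)_{j-1}\le\operatorname{ord}(j-2)!+e_j,\qquad e_j=\max_{1\le i<j}\operatorname{ord}(2a+1+2i).$$
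So the ratio has valuation at least $(j-1)e-\operatorname{ord}(j(j-1))-e_j$. This is positive provided $q^{j-1}>jp^{e_j}$.

If $j\le q$, then $p^{e_j}\le j-1$, and $q^{j-1}>j(j-1)$. If $j>q$, put $X=q^{(j-1)/2}$. Then $2j<X$ and $p^{e_j}<2a+1+2j<2X$, so $jp^{e_j}<X^2$. Thus all the ratios lie in $p\Z_p$, and $\sum T_j\ne0$. This is a contradiction.
\end{proof}

\section{Arrangements of rank three}

\begin{proposition}\label{three}
An irreducible real locus configuration of rank three is a Coxeter arrangement, $A_3(\kappa)$ or $C_3(a,b)$.
\end{proposition}

The proof occupies this section. We draw $\Sigma$ on the unit sphere and call its great circles lines. The lines through a vertex form a planar locus configuration. A vertex is {\it double} or {\it triple} if it lies on two or three lines. A triple vertex on a light line has type $A_2(a)$, and any mirror through it may be taken as the line of multiplicity $a$.

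By Lemma \ref{plane}(ii), no chamber has an obtuse angle, and the right angles are those at double vertices. By Gauss-Bonnet, all chambers are triangles. None of them has two right angles. Otherwise its base would lie on the equator $P^\perp$ of its apex $P$, the same would hold for all triangles around $P$, and $\Sigma$ would be reducible.

Let an edge $e$ of a triangle have adjacent angles $x,y$ and opposite angle $\vartheta$. Then
\begin{equation}\label{cos}
\cos\vartheta=\sin x\sin y\,(\cos|e|-\cot x\cot y).
\end{equation}
In particular $|e|<\pi/2$. We will use the following facts.

\begin{itemize}
\item[(E1)] We have $x+y>\pi/2$. Hence, by Lemma \ref{plane}(iv), if $e$ lies on a light line and neither end is double, then one end is triple.
\item[(E2)] We have $\cot x\cot y\le\cos|e|$, with equality if and only if $\vartheta=\pi/2$.
\item[(E3)] If $y=\pi/2$, then $\cos\vartheta=\sin x\cos|e|$.
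\item[(E4)] Take a line at distance $d$ from a point $P$, and a ray from $P$ at angle $\epsilon$ to the perpendicular. They meet at an angle with cosine $\cos d\sin\epsilon$, at the distance $\rho$ from $P$ given by $\cot\rho=\cot d\cos\epsilon$.
\end{itemize}

We argue by induction on the maximal multiplicity. If $\Sigma^-$ is empty, all lines are mirrors by Lemma \ref{plane}(i). Suppose $\Sigma^-$ is irreducible of rank three. If it were not Coxeter, it would by induction contain a subsystem $A_2(\kappa)$ with $\kappa\ge2$, contrary to Lemma \ref{arith}. So two cases remain.

{\it Case I.} There is a vertex $P$ on a heavy line such that every heavy line passes through $P$ or is the equator $P^\perp$.

{\it Case II.} $\Sigma^-$ is a Coxeter arrangement of type $A_3$, $B_3$ or $H_3$. Then all heavy lines are mirrors by Lemma \ref{plane}(i).

\begin{lemma}
In Case I, every line through $P$ is a mirror.
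\end{lemma}

\begin{proof}
Let $\beta$ pass through $P$. At a vertex of $\beta$ other than $\pm P$, the only possible heavy lines are $\beta$ and $P^\perp$. By Lemma \ref{plane}(i), $s_\beta$ preserves the lines at this vertex. So $s_\beta$ preserves the set of lines not through $P$, with multiplicities.

Write $\delta=\delta_Pg$, where $\delta_P$ collects the lines through $P$. Applying Lemma \ref{basic}(ii) to $\delta$ and $\delta_P$ gives
$$\Delta g+2(\nabla\log\delta_P,\nabla g)=g\sum_{\alpha(P)\ne0}m_\alpha(m_\alpha-1)\alpha^{-2}.$$
Comparing this with its image under $s_\beta$, we get $(\nabla\log(\delta_P/s_\beta\delta_P),\nabla g)=0$. The ratio $\delta_P/s_\beta\delta_P$ depends only on the polar angle around $P$. If it is not constant, then $g$ is invariant under rotations about $P$, and $\Sigma$ is reducible. So it is constant, and $\beta$ is a mirror.
\end{proof}

Thus in Case I the $p$ lines through $P$ form a Coxeter arrangement with gaps $\omega=\pi/p$. Let $\tau_0=Pw_0w_1$ be a triangle at $P$. Let $\alpha_i$ be the line $Pw_i$ and $m_i$ its multiplicity, and let $\beta$ be the line $w_0w_1$. The numbers $m_0,m_1$ are not both $1$. Any vertex on $\alpha_i$ at a distance from $P$ strictly between $0$ and $\pi/2$ has type $(m_i,1^r)$. This applies to $w_i$, so $\beta$ is light. Put $c=4\cos^2\omega$. This is an algebraic integer, so for $p\ge3$ it is rational only if $p=3,4,6$, when $c=1,2,3$.

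\medskip
{\bf Step 1.} {\it We have $p\ge3$, and one of $w_0,w_1$ is double.}

Suppose neither is double, as is forced if $p=2$. Let $x_i$ be the angle of $\tau_0$ at $w_i$, and $x_i'$ that of the triangle $\tau_1=w_0w_1z$ across $\beta$. If $p=2$, Lemma \ref{plane}(v) gives $x_i'\le x_i$, strictly for some $i$. This contradicts (E2).

Let $p\ge3$. By (E1) we may assume that $w_0$ is triple, so $x_0\ge\pi/3$. If $w_1$ is not triple, then $x_1\le\pi/2-x_1'<x_0'=\pi-2x_0$, and the angles of $\tau_0$ add up to less than $\pi$. So both are triple. Then $\tau_1$ has three light sides, and by Lemma \ref{plane}(vi) it has a right angle at $z$. By (E2) and (\ref{triple}), $\cos|w_0w_1|=m_0m_1\cot x_0\cot x_1$. Using (\ref{cos}) for $\tau_0$, we get
$$m_0^2m_1^2<(2m_0+1)(2m_1+1),\qquad c=\frac{(m_0m_1-1)^2}{(m_0+1)(m_1+1)} .$$
The inequality leaves the pairs $\{1,m\}$ with $m\le6$, and $\{2,2\}$. Only the last one makes $c$ a positive integer.

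So let $m_0=m_1=2$. The other triangles at $z$ are $w_0zz_0$, $w_1zz_1$ and $zz_0z_1$, with $z_i\in\alpha_i$. The first two are congruent, so the third is isosceles. Let $\chi,\chi'$ be the angles of the first and the third at $z_0$. Repeated use of (E3) gives
$$\cos|w_0z|=2/\sqrt5,\quad \cos\chi=\sqrt{2/3},\quad \cos|zz_0|=1/\sqrt2,\quad \cot\chi'=1/\sqrt2 .$$
Thus $\chi+\chi'=\pi/2$. Lemma \ref{plane}(iii) at $z_0$ gives $5/(2b+1)=\tan^2\chi=1/2$, which is impossible.

\medskip
{\bf Step 2.} {\it If $w_0$ is double, then $w_1$ is triple.}

Let $\tau_1=w_0w_1z$ be the triangle across $\beta$, so that $z\in\alpha_0$. Let $\gamma$ be the line $w_1z$. Let $\tau_2=w_1zz'$ be the triangle across $w_1z$, and $\tau_3=zz'z''$ the one across $zz'$. Denote by $\phi,\phi',\phi''$ the angles of $\tau_0,\tau_1,\tau_2$ at $w_1$, and by $\psi,\psi',\psi''$ the angles of $\tau_1,\tau_2,\tau_3$ at $z$. By (E3) and (E2),
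\begin{equation}\label{ladder}
\cos\psi\sin\phi=\cos\omega\sin\phi',\qquad \cot\phi''\cot\psi'\le\cot\phi'\cot\psi=\cos|w_1z| .
\end{equation}
Suppose $w_1$ is not triple. As $\gamma$ is light, $z$ is triple by (E1). So $\psi=\phi_{m_0}$, and
\begin{equation}\label{ratio}
m_0\cot\phi''\le\cot\phi' .
\end{equation}
But $w_1$ has type $(m_1,1^r)$ with $r\ge3$, so $\phi''\le\phi'$. Hence $m_0=1$ and $\phi''=\phi'$. Then $m_1\ge2$, so $r=3$ and $\phi+\phi'=\pi/2$. By (\ref{ladder}) and Lemma \ref{plane}(iii), $c=\tan^2\phi=(2m_1+1)/3$. This forces $c=3$, so $\phi+\omega=\pi/2$, contrary to (E1).

\medskip
{\bf Step 3.} {\it If $p=3$ or $4$, then $\Sigma$ is $A_3(\kappa)$ or $C_3(a,b)$.}

Since $w_1$ is triple, we have $\gamma=s_{\alpha_1}\beta$, $\phi''=\phi=\phi_{m_1}$ and $z'\in\alpha_1$. For any $p$, (\ref{ladder}) becomes
\begin{equation}\label{ladder2}
\cos^2\psi=\frac c{2m_1+2},\qquad \cot\psi'\le m_1\cot\psi ,
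\end{equation}
with equality if and only if $z'$ is double. If $z$ is triple, then $m_1+1=c(m_0+1)$. If not, then $\psi+\psi'\le\pi/2$. In that case $\tan^2\psi\le\tan\psi\cot\psi'\le m_1$, which means $c\ge2$, and for $c=2$ both inequalities are equalities.

So for $p=3$, the vertex $z$ is triple and $m_0=m_1$. For $p=4$ there are two options. Either $z$ is triple and $m_1=2m_0+1$, and we put $b=0$. Or $z$ has type $C_2(m_0,b)$ with $2m_0+1=m_1(2b+1)$, and $zz'$ lies on the equator.

Put $\kappa=m_1$. In each case the sides of $\tau_0,\tau_1,\tau_2$ belong to $A_3(\kappa)$, respectively $C_3(m_0,b)$, where $\beta=e_1-y$, $\alpha_1=e_1-e_2$, and $\alpha_0=e_2-e_3$, respectively $\alpha_0=e_2$. By (E4), $z$ and $z'$ are at distance at least $\pi/2$ from $P$. So these three triangles cover a fundamental domain for $\langle s_{\alpha_0},s_{\alpha_1}\rangle$ in the hemisphere centered at $P$. This group preserves $\Sigma$, so $\Sigma$ is the arrangement named.

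\medskip
{\bf Step 4.} {\it The case $p\ge5$ is impossible.}

By (E4), $|Pz|<\pi/2$, so $z$ has type $(m_0,1^r)$.

(a) Let $r=2$. Then $c=3$ and $m_1=3m_0+2$. The line $zz'$ is $s_{\alpha_0}\gamma$. Let $\chi,\chi'$ be the angles of $\tau_2,\tau_3$ at $z'$. By (E4), $z'$ lies on the equator and $\cos\chi=2\cos\phi$, that is, $\tan^2\chi=(m_1-1)/2$. So $z'$ is neither double nor triple, and $\chi+\chi'\le\pi/2$. We have $z''\in\alpha_0$, and the angle of the triangle $Pz'z''$ at $z''$ has cosine $-\cos\omega\cos(\chi+\chi')$. This angle is not obtuse, so $\chi+\chi'=\pi/2$. Lemma \ref{plane}(iii) now gives $(m_1-1)(2b-3)=6$. But $m_1-1=3m_0+1$ does not divide $6$.

(b) Let $r\ge3$. Then the lines $zz'$ and $zz''$ are light.

Suppose $z'$ is double, so that $\cot\psi'=m_1\cot\psi$. Then $z''\in\alpha_1$ is triple by (E1), so $\tau_3$ has angle $\phi$ at $z''$. By (E3), $\psi''=\psi'$. Hence $m_0=1$ or $r=3$, by Lemma \ref{plane}(v). If $m_0=1$, then $\psi'=\psi$ and $m_1=1$. If $r=3$, then $\psi+\psi'=\pi/2$, so $\tan^2\psi=m_1$ and $c=2$. Both are excluded.

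Suppose $z'$ is not double. Then it is triple by (E1), so $\tau_2$ is isosceles, and $\tau_3$ has angle $\phi'$ at $z'$. By (E2),
$$\cot\phi'\cot\psi''\le\cos|zz'|=\cos|zw_1|=\cot\phi'\cot\psi .$$
So $\psi''\ge\psi$. By Lemma \ref{plane}(v), $m_0=1$ and $\psi'=\psi\le\pi/4$. Bisecting $\tau_2$, we get $\cos|zw_1|=\cot\phi\cot(\psi/2)$. Therefore $m_1=\cot(\psi/2)\tan\psi=1+1/\cos\psi$. This number lies strictly between $2$ and $3$, a contradiction.

This completes Case I.

\medskip
{\bf Step 5.} {\it In Case II, $\Sigma$ is a Coxeter arrangement.}

We may assume that there are light lines. Let $T=POP'$ be a chamber of $\Sigma^-$, with angles $\pi/3,\pi/2,\pi/k$ at $P,O,P'$, where $k=3,4,5$. It is cut by a light line. The sides at $P$ have the same multiplicity $a\ge2$ in $\Sigma$. We have $|PO|<|PP'|<\pi/2$. Also $\tan^2|PO|$ equals $2$ for $k=3$ and is at most $1/2$ otherwise.

Suppose first that no light line passes through $P$. Let $\tau_0\subset T$ be the triangle at $P$. Its base is light, $p=3$ and $m_0=m_1=a$. For $p\ge3$, Step 1 used only that the base is light and that $\alpha_0,\alpha_1$ are mirrors. So we may assume that $w_0$ is double, and use the notation of Step 2. The vertex $w_1$ is not triple, since otherwise (E4) would give $|Pz|>\pi/2$, whereas $z\in T$.

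If $\gamma$ is light, then $\psi=\phi_a$, and (\ref{ratio}) gives $\phi''>\phi'$. So $w_1$ is not of type $(a,1^r)$. It is therefore a vertex of $T$, and $\phi+\phi'+\phi''\le\pi/2$. But by (E1), $\phi>\pi/6$, $\phi'>\pi/2-\psi$ and $\phi''>2\psi-\pi/2$. The sum exceeds $\pi/6+\psi>\pi/2$, a contradiction.

So $\gamma$ is heavy. Then $T=\tau_0\cup\tau_1$, $w_1=O$ and $z=P'$. By (\ref{ladder}), $\cot^2\phi=4\cos^2(\pi/k)$, and by Lemma \ref{plane}(iii) this is a ratio of odd integers. Hence $k=3$, the line $\beta$ bisects $T$, and $\Sigma$ is a Coxeter arrangement of type $B_3$.

Suppose now that a light line passes through $P$. Let $w\in T$ be the next vertex on it. The two gaps at $P$ adjacent to this line add up to at most $\pi/3$. So by (E1), the two adjacent angles at $w$ add up to more than $2\pi/3$. By Lemma \ref{plane}(iv) and (\ref{triple}), $w$ is double. No triangle has two right angles, so exactly one light line enters $T$ at $P$. It is the bisector, by Lemma \ref{plane}(i).

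Use the notation of Step 2, with $p=6$, $\alpha_0$ the bisector and $\alpha_1=PP'$. The line $\beta$ meets both sides at $P$ at the same distance, so $|Pw_1|\le|PO|<|PP'|$. Thus $w_1$ has type $(a,1^r)$, and $\beta,\gamma$ are light. We have $\psi\le\pi/3$ by Lemma \ref{plane}(vi). Hence $\phi'>\pi/6$ and $\phi>\pi/3$ by (E1), and $w_1$ is triple. By (E4), $\tan^2|Pz|=2(a-1)$. On the other hand $z\in T$, and the length of the bisector in $T$ has squared tangent $\frac43\tan^2|PO|$. So $a=2$, $k=3$, and $z$ is interior to $T$. By (\ref{ladder2}), $\psi=\pi/4$, so $z$ has type $(1,1^3)$. This is ruled out by Step 4(b), which did not use that $\alpha_0$ is a mirror.

Proposition \ref{three} is proved. \qed

\section{Proof of Theorem \ref{real}}

Conditions (i) and (ii) are equivalent by Theorem \ref{gor} and Proposition \ref{lower}. The rank two subsystems of $A_r(\kappa)$ and $C_{r+1}(a,b)$ are Coxeter or of the form $C_2(a',b')$, where $C_2(a',0)=A_2(a')$. These satisfy (B): at mirrors by symmetry, and at light lines by (\ref{eq}). So (iii) implies (ii).

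It remains to identify an irreducible non-Coxeter locus configuration $\Sigma$ of rank at least three. In this section we rescale normals freely. Every irreducible subsystem of rank two lies in an irreducible one of rank three. So by Proposition \ref{three}, all heavy hyperplanes are mirrors, and $\Sigma$ has a subsystem $A_2(\kappa)$ with $\kappa\ge2$. Choose the largest such $\kappa$.

Call normals $\beta_1,\beta_2$ of light hyperplanes a {\it standard pair} if they span a subsystem $A_2(\kappa)$, with $(\beta_i,\beta_i)=\kappa+1$ and $(\beta_1,\beta_2)=\kappa$. Consider an irreducible rank three subsystem containing such a pair. By maximality of $\kappa$, it is $A_3(\kappa)$ or $C_3(a,b)$ with the same $\kappa$, and we may choose its coordinates so that $\beta_i=e_i-y$. Inspecting these two systems, we find the following for any normal $\gamma$ of $\Sigma$ with $(\gamma,\beta_1)=1$.

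\begin{itemize}
\item[(T1)] If $(\gamma,\gamma)=2$, then $(\gamma,\beta_2)$ is $-1$, $0$ or $1$. Correspondingly, $\gamma$ is $\beta_1-\beta_2$, or $e_1-e_3$ in a subsystem of type $A$, or $e_1+e_2$ in a subsystem of type $C$.
\item[(T2)] If $(\gamma,\gamma)=1$, then $(\gamma,\beta_2)$ is $0$ or $3/2$.
\end{itemize}
Indeed, besides the three vectors in (T1) and $e_1$, the normals scaled in this way have squared lengths $\frac1\kappa$, $\frac1{\kappa+1}$, $\frac{\kappa+1}{\kappa^2}$ and $\frac{\kappa+1}{(\kappa-1)^2}$. The last belongs to $e_1+y$ in type $C$, where $\kappa\ge3$. It is less than $1$ unless $\kappa=3$, and then $(\gamma,\beta_2)=3/2$.

Choose $\beta_1,\dots,\beta_r$, any two of which form a standard pair, with $r$ as large as possible. Together with their differences they give a copy $\Sigma_A\subset\Sigma$ of $A_r(\kappa)$.

\begin{lemma}\label{extend}
Let $\gamma\notin\Sigma_A$ be a normal that is not orthogonal to $\Sigma_A$. Then for some $i\neq j$ and $k\ne i$ it lies in the subsystem spanned by $\beta_i,\beta_j,\rho$. Here $\rho=e_i+e_k$ in a subsystem of type $C$ containing $\beta_i=e_i-y$ and $\beta_k=e_k-y$. The first subsystem has type $A$ if $k\ne j$.
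\end{lemma}

\begin{proof}
For some $i,j$, the vectors $\gamma,\beta_i,\beta_j$ span an irreducible subsystem of rank three. If it has type $C$, take $k=j$. Otherwise it contains a heavy normal $\rho$ with $(\rho,\rho)=2$, $(\rho,\beta_i)=1$ and $(\rho,\beta_j)=0$. Apply (T1) to the pairs $\beta_i,\beta_k$. If some $(\rho,\beta_k)=-1$, the whole subsystem lies in $\Sigma_A$, which is false. If $(\rho,\beta_k)=0$ for all $k\ne i$, then $s_\rho\beta_i$ can be added to our family, contrary to the choice of $r$. So $(\rho,\beta_k)=1$ for some $k\ne i$.
\end{proof}

If there is no such $\gamma$, then $\Sigma=\Sigma_A$ by irreducibility. Otherwise we may assume that $\beta_1=e_1-y$ and $\beta_2=e_2-y$ lie in a subsystem $C_3(a,b)$. Let $k\ge3$. Since $e_1+e_2=2e_1-\beta_1+\beta_2$, we have $(e_1+e_2,\beta_k)=2(e_1,\beta_k)$. So (T1) and (T2) force $(e_1,\beta_k)=0$. Put $e_k=\beta_k+y$. Then $e_1,\dots,e_r$ are orthonormal and orthogonal to $y$. The mirrors $\beta_i-\beta_j$ permute the $e_i$ and fix $y$. Hence $\Sigma$ contains a copy $\Sigma_C$ of $C_{r+1}(a,b)$.

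Next, a pair $\beta_i,\beta_j$ lies in only one subsystem of type $C$. By symmetry it suffices to treat $\beta_1,\beta_2$. Suppose $e_1+d$, $e_2+d$, $y+d$ are the coordinate vectors of another one. Then $2(d,e_i)=-(d,d)$ and $(d,\beta_i)=0$ for $i=1,2$. The vectors $\beta_1$ and $\bar\beta_2=-e_2-y$ also form a standard pair, and
$$(e_1+d,\bar\beta_2)=(d,d),\qquad (e_1+e_2+2d,\bar\beta_2)=2(d,d)-1 .$$
By (T2) and (T1), $(d,d)\in\{0,\frac32\}\cap\{0,\frac12,1\}$. So $d=0$.

Finally, let $\gamma$ be a normal that is not orthogonal to $\Sigma_C$. The vectors $\pm e_i-y$ span the same space as $\Sigma_C$. After changing the signs of some $e_i$, which gives another family of size $r$, we may assume that $\gamma$ is not orthogonal to $\Sigma_A$. If $\gamma\notin\Sigma_A$, then by Lemma \ref{extend} and the uniqueness just proved, $\gamma$ lies in the subsystem spanned by $\beta_i,\beta_j$ and $e_i+e_k$. This is either the subsystem $C_3(a,b)$ spanned by $e_i,e_j,y$, or a subsystem of type $A$, whose six hyperplanes already occur in $\Sigma_C$. So $\gamma\in\Sigma_C$, and $\Sigma=\Sigma_C$ by irreducibility. \qed

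\medskip
{\bf Remark.} By Theorems \ref{real} and \ref{BL}, the real planar arrangements with Gorenstein $Q$ are those given by a Wronskian with only real zeros. The ones in which every heavy line is a mirror were constructed by Muller \cite{Mu} and made explicit in \cite{FJ}. Muller asked whether there are any others. Lemma \ref{arith} excludes those with $\Sigma^-=A_2(a)$, $a\ge 2$, which is all that is needed in higher rank. We have not settled the question in general.

\end{document}
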